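\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,mathtools,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pn}{\mathcal{P}_n}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\card}{\mathrm{card}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\ve}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title[$L^p$-norms of Epstein zeta functions]{$L^p$-norms of Epstein zeta functions and \\ moments for generic quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the $L^p$-norm problem of Iwaniec and Sarnak for the Eisenstein series of type $(n-1,1)$ on $\SL_n(\Z)$ or, equivalently, for the Epstein zeta function on its critical line. For every $n\ge 3$ we prove that the $L^p$-norms over compact sets are $O(t^\ve)$ whenever $p\le 2n-2$. This settles the $L^4$-norm problem for these series in every higher rank, and the range of $p$ is optimal up to a bounded additive term. For $n\ge5$ we find the exact growth exponent for all $p$ outside an interval of bounded length. It follows that the zeta function of almost every positive definite form is $O(t^{1/(2n-2)+\ve})$ on the critical line. The proofs rest on a moment estimate for Siegel transforms whose order is about twice as large as that allowed by Rogers' formula.
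\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $Q$ be a positive definite real symmetric $n\times n$ matrix, and write $Q[x]:=x^{T}Qx$. The \textsl{Epstein zeta function}
\[ \zeta_Q(s):=\sum_{x\in\Z^n\smallsetminus\{0\}}Q[x]^{-s} \]
continues meromorphically to the complex plane, with a single simple pole at $s=n/2$, and satisfies
\begin{equation}\label{fe}
\pi^{-s}\Gamma(s)\zeta_Q(s)=(\det Q)^{-1/2}\pi^{s-n/2}\Gamma(\tfrac n2-s)\zeta_{Q^{-1}}(\tfrac n2-s).
\end{equation}
Its critical line is thus $\mathrm{Re}\,s=n/4$. As a function on the forms of determinant one, $E(Q,s):=\zeta_Q(ns/2)/\big(2\zeta(ns)\big)$ is the Eisenstein series on $\SL_n(\Z)$ attached to the parabolic subgroup of type $(n-1,1)$. If $n\ge3$ and $\mathrm{Re}\,s=1/2$, then $|\zeta(ns)|\asymp1$, so that estimating $E$ on the unitary axis is the same as estimating $\zeta_Q$ on the critical line.

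For $n=2$, a conjecture going back to Iwaniec and Sarnak \cite{IS, Sar} predicts that every $L^p$-norm of $E(\cdot,\frac12+it)$ over a compact set is $O(t^\ve)$. The case $p=\infty$ contains the Lindel\"of hypothesis. The case $p=4$, known as the \textsl{$L^4$-norm problem}, was established by Spinu \cite{Spi}; see also \cite{Hum}, and \cite{KKL, BH} for mean square bounds in the $t$-aspect. To discuss larger $n$ we need some notation. Let $\Sym_n$ be the space of real symmetric $n\times n$ matrices, equipped with Lebesgue measure, and let $\Pn\subset\Sym_n$ be the cone of positive definite ones. Since $\zeta_{cQ}(s)=c^{-s}\zeta_Q(s)$, it makes no difference whether one integrates over compact subsets of $\Pn$ or of the symmetric space $\{Q\in\Pn:\det Q=1\}$. The dimension of the latter will be denoted by
\[ N:=\tfrac12(n^2+n-2). \]

\begin{defn}\label{mudef}
For $2\le p\le\infty$, let $\mu_n(p)$ be the infimum of all $\mu\in\R$ such that, for every compact $\Omega\subset\Pn$, the norm of the function $Q\mapsto\zeta_Q(\frac n4+it)$ in $L^p(\Omega)$ is $O\big((1+|t|)^\mu\big)$.
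\end{defn}

One has $\mu_n(2)=0$; the distribution of the $L^2$-mass was determined by Zhang \cite{Zh}. At the other end, Blomer \cite{Bl} proved that $\mu_n(\infty)=(n-2)/4$ for $n\ge4$. So the prediction of Iwaniec and Sarnak cannot hold for all $p$ in higher rank, and one is led to ask for which $p$ it survives. As far as we are aware, for $n\ge3$ the number $\mu_n(p)$ has not been known for any $2<p<\infty$. Our main result is the following.

\begin{thm}\label{main}
Let $n\ge3$.
\begin{itemize}
\item[\rm(i)] If $2\le p\le 2n-2$, then $\mu_n(p)=0$. Moreover, for any compact $\Omega\subset\Pn$, any $\ve>0$ and any $T\ge2$,
\begin{equation}\label{supbound}
\int_\Omega\ \sup_{T\le t\le T+1}\big|\zeta_Q(\tfrac n4+it)\big|^{2n-2}\,dQ\ll_{\Omega,\ve}T^\ve.
\end{equation}
\item[\rm(ii)] If $n\ge5$ and $p\ge\frac{4N}{n-4}=2n+10+\frac{36}{n-4}$, then $\mu_n(p)=\frac{n-2}4-\frac Np$.
\smallskip
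\item[\rm(iii)] For every $p\ge2$ one has $\mu_n(p)\ge\max\big(0,\frac{n-2}4-\frac Np\big)$. In particular, $\mu_n(p)>0$ if $p>2n+6+\frac8{n-2}$.
\end{itemize}
\end{thm}

The transition to polynomial growth therefore takes place at $p=2n+O(1)$. We do not locate it exactly: for $n\ge5$, the exponents between the ranges of (i) and (ii), which fill an interval of length $12+\frac{36}{n-4}$, are left open. Since $2n-2\ge4$, however, the $L^4$-norm problem is covered in all ranks.

\begin{cor}\label{L4}
For every $n\ge3$ and $\ve>0$, the $L^4$-norm of $E(\cdot,\frac12+it)$ over any fixed compact set is $O\big((1+|t|)^\ve\big)$.
\end{cor}

Theorem \ref{main} also yields moment bounds of Lindel\"of strength, as well as pointwise bounds, for the zeta function of a generic form.

\begin{cor}\label{generic}
Let $n\ge3$. For almost every $Q\in\Pn$ the following hold for every $\ve>0$:
\begin{itemize}
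\item[\rm(i)] $\displaystyle\int_0^T\big|\zeta_Q(\tfrac n4+it)\big|^{2n-2}\,dt\ll_{Q,\ve}T^{1+\ve}$ for all $T\ge1$;
\smallskip
\item[\rm(ii)] $\zeta_Q(\tfrac n4+it)\ll_{Q,\ve}(1+|t|)^{\frac1{2n-2}+\ve}$ for all $t\in\R$.
\end{itemize}
\end{cor}

For comparison, the convexity exponent in (ii) is $n/4$, the best exponent valid for all forms is $(n-2)/4$ when $n\ge4$, and the second moment gives $1/2$ for almost all forms. The exponent in (ii) tends to zero as $n\to\infty$.

\smallskip

The approximate functional equation expresses $\zeta_Q$ through \textsl{Siegel transforms}, that is, sums of a fixed function over the points of a varying lattice. Since the work of Rogers and Schmidt \cite{Rog, Sch1}, the standard way to control such sums for generic lattices has been to compute their moments and apply the Borel--Cantelli lemma; see \cite{Van} for higher moments in the setting of values of quadratic forms. But Rogers' formula applies only to moments of order less than $n$, and those of higher order are in general infinite. We go further by integrating over a compact set and transposing the resulting counting problem: $2k$ vectors in $\Z^n$ are regarded as $n$ vectors in $\Z^{2k}$. This leads to the following mean value theorem. Put $\eta_j:=1$ for $j\le k$ and $\eta_j:=-1$ for $j>k$, and for $\xx=(x_1,\dots,x_{2k})\in(\Z^n)^{2k}$ and $\tau\in\R^{2k}$ define
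\[ A_\xx(\tau):=\sum_{j=1}^{2k}\eta_j\tau_j\,x_jx_j^T\in\Sym_n . \]

\begin{thm}\label{count}
Let $n\ge3$, let $k=n-1$, and let $J\subset\R_{>0}$ be a compact interval. Then for any $M,\Delta\ge1$ and $\ve>0$,
\[ \sum_{\|x_1\|,\dots,\|x_{2k}\|\le M}\vol\big\{\tau\in J^{2k}:\|A_\xx(\tau)\|\le\Delta\big\}\ll_{n,J,\ve}\Delta^{kn}M^{k(k-1)+\ve}. \]
\end{thm}

The exponent of $M$ is optimal, as the tuples with $x_{k+j}=x_j$ show. We deduce Theorem \ref{count} from an integrability property of the function $\alpha$ of Eskin, Margulis and Mozes \cite{EMM} along a family of orbits of $\mathrm O(k,k)$ in the space of lattices in $\R^{2k}$. The main point is that the variation of $\tau$, used at every scale together with the group, makes the exponent $k+1$ attainable. The contraction inequalities needed for this are obtained by a bordering argument of the kind used by Hua \cite{Hua} to evaluate matrix integrals. Sharp inequalities of this type for full horospherical subgroups appear in \cite{KKLM}. For Theorem \ref{main}(ii) we also use the idea of G\"otze and Margulis \cite{BGHM} of majorizing theta sums by $\alpha$.

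\smallskip

The paper is organized as follows. In \S\ref{lattices} we introduce a condition on a unipotent group which guarantees moment bounds for $\alpha$, and in \S\ref{examples} we verify it for three groups. Theorem \ref{count} is proved in \S\ref{meanvalue} and applied to zeta functions in \S\ref{zeta}. Some open questions are collected in \S\ref{cr}. Throughout, vectors and multivectors carry Euclidean norms, and matrices carry operator norms. Implied constants may depend on dimensions, on $\ve$, and on compact sets that have been fixed.

\section{Moment estimates for random lattices}\label{lattices}

Let $\Lambda$ be a unimodular lattice in $\R^d$. For a subgroup $\Gamma\subset\Lambda$ with basis $v_1,\dots,v_i$, put $\|\Gamma\|:=\|v_1\wedge\dots\wedge v_i\|$, with $\|\{0\}\|:=1$, and define
\[ \alpha(\Lambda):=\max_{\Gamma\subset\Lambda}\|\Gamma\|^{-1}\ge1 . \]
We extend $\alpha$ to all lattices by making it invariant under dilations. Clearly $\alpha(g\Lambda)\asymp\alpha(\Lambda)$ when $g^{\pm1}$ are bounded. By a lemma of Schmidt \cite[Lemma 2]{Sch2}, for lattices of covolume $\asymp1$ and $\rho\ge1$ one has
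\begin{equation}\label{lip}
\card\{w\in\Lambda:\|w\|\le\rho\}\ll\rho^d\alpha(\Lambda).
\end{equation}
A multivector will be called \textsl{decomposable} if it is a nonzero wedge product of vectors. Our first lemma is a form of the system of inequalities of \cite[\S5]{EMM}; the use of a weighted maximum follows \cite{BQ}.

\begin{lem}\label{chain}
Let $s>0$ and $L,A_0,\dots,A_{m-1}\ge1$. Let $(\mathcal F_i)$ be a filtration, and for $0\le i<m$ let $g_i$ be an $\mathcal F_{i+1}$-measurable random element of $\SL_d(\R)$ with $\|g_i^{-1}\|\le L$. Suppose that
\[ \E\big[\|g_iv\|^{-s}\mid\mathcal F_i\big]\le A_i\|v\|^{-s}\quad\text{for all decomposable }v. \]
Then for every unimodular lattice $\Lambda$,
\[ \E\,\alpha(g_{m-1}\cdots g_0\Lambda)^s\ll_{s,L}d^mA_0\cdots A_{m-1}\,\alpha(\Lambda)^s. \]
\end{lem}

\begin{proof}
Put $\lambda:=L^d$. Give a subgroup $\Gamma$ of rank $j$ the weight $\phi(\Gamma):=\lambda^{-j(d-j)}\|\Gamma\|^{-1}$, and let $f(\Lambda)$ be the largest weight of a subgroup of $\Lambda$. It is attained at a primitive subgroup, and $1\le f\asymp_L\alpha$.

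Let $\Gamma\ne\Gamma'$ be primitive of the same rank $j$. Then $\Gamma\cap\Gamma'$ and $\Gamma+\Gamma'$ have ranks $j-l$ and $j+l$ for some $l\ge1$. The inequality $\|\Gamma\cap\Gamma'\|\,\|\Gamma+\Gamma'\|\le\|\Gamma\|\,\|\Gamma'\|$, see \cite[Lemma 5.6]{EMM}, gives
\[ \phi(\Gamma)\phi(\Gamma')\le\lambda^{-2l^2}\phi(\Gamma\cap\Gamma')\phi(\Gamma+\Gamma')\le\lambda^{-2}f(\Lambda)^2 . \]
Hence for each $0<j<d$ at most one primitive subgroup of rank $j$ has weight greater than $f(\Lambda)/\lambda$; call these subgroups exceptional. Every other primitive $\Gamma$ satisfies $\phi(g_i\Gamma)\le f(\Lambda)$. Therefore
\[ f(g_i\Lambda)^s\le f(\Lambda)^s+\sum_{\Gamma\text{ exceptional}}\phi(g_i\Gamma)^s, \]
and so $\E[f(g_i\Lambda)^s\mid\mathcal F_i]\le dA_if(\Lambda)^s$ for every $\Lambda$. It remains to iterate.
\end{proof}

Now let $b=(b_R)_{R>0}$ be a continuous family of diagonal matrices in $\SL_d(\R)$ with $b_{RR'}=b_Rb_{R'}$. Let $U\subset\SL_d(\R)$ be a closed connected unipotent subgroup which is normalized by $b$ and such that $b_R^{-1}ub_R\to I$ as $R\to\infty$ for each $u\in U$. Write $du$ for Haar measure on $U$.

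\begin{defn}\label{expanding}
Given $s>0$, the pair $(b,U)$ is \textsl{$s$-expanding} if for every decomposable $v$ and every compact $C\subset U$,
\[ \sup_{R\ge1}\int_C\|b_Ruv\|^{-s}\,du<\infty. \]
\end{defn}

No uniformity in $v$ is required here, which makes the condition easier to check. Uniformity can then be recovered at a small cost.

\begin{prop}\label{uniform}
Let $(b,U)$ be $s$-expanding, let $C\subset U$ be compact, and let $\ve>0$. Then for all $R\ge1$:
\begin{itemize}
\item[\rm(i)] $\int_C\|b_Ruv\|^{-s}\,du\ll R^\ve\|v\|^{-s}$, uniformly in decomposable $v$;
\smallskip
\item[\rm(ii)] $\int_C\alpha(b_Ru\Lambda)^s\,du\ll R^\ve\alpha(\Lambda)^s$, uniformly in $\Lambda$.
\end{itemize}
\end{prop}

\begin{proof}
Enlarging $C$ and rescaling $du$, assume that $C$ has measure one.

(i) Let $\Psi(R)$ be the supremum of the integral over decomposable unit vectors; this is a locally bounded function. Choose a compact $C'\subset U$ containing $b_R^{-1}C^{-1}b_RC$ for all $R\ge1$. By invariance of $du$, for $R,R'\ge1$ and $u'\in C$ we have
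\[ \int_C\|b_{R'R}uv\|^{-s}\,du\le\int_{C'}\|b_{R'}u'b_Ruv\|^{-s}\,du. \]
Averaging over $u'$ bounds the left-hand side by $\Psi(R')\int_{C'}\|b_Ruv\|^{-s}\,du$. For each decomposable unit vector $v$ there is an $R\ge2$ with $\int_{C'}\|b_Ruv\|^{-s}\,du<R^\ve$, and this inequality persists in a neighborhood of $v$. By compactness, finitely many values $R_1,\dots,R_h\ge2$ serve all $v$. Thus $\Psi(R)\le\max_iR_i^\ve\Psi(R/R_i)$ for large $R$, whence $\Psi(R)\ll R^\ve$.

(ii) Fix $R\ge2$, and let $u_0,\dots,u_{m-1}$ be independent and uniformly distributed in $C$. Then $b_Ru_{m-1}\cdots b_Ru_0=b_{R^m}\tilde u$, where $\tilde u$ is the product of the elements $b_{R^i}^{-1}u_ib_{R^i}$. These tend to $I$ geometrically, so there is a compact $C''\subset U$, independent of $m$, which always contains $\tilde u^{-1}C$. By (i) and Lemma \ref{chain},
\[ \int_C\alpha(b_{R^m}u\Lambda)^s\,du\le\int_{C''}\E\,\alpha(b_{R^m}\tilde uu\Lambda)^s\,du\ll_R(cR^\ve)^m\alpha(\Lambda)^s, \]
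where $c$ does not depend on $R$. Taking $R$ with $R^\ve\ge c$ gives the claim, with $2\ve$ in place of $\ve$, along the powers of $R$. The general case follows.
\end{proof}

\section{Three expanding pairs}\label{examples}

Fix $k\ge2$. Denote the coordinates in $\R^{2k}$ by $w_1,\dots,w_k,w_1',\dots,w_k'$, let $q$ be the symmetric bilinear form with $q(w,w)=2\sum_iw_iw_i'$, and let $G:=\mathrm O(q)$.

For $1\le r\le k$, write $\R^{2k}=V_+\oplus V_0\oplus V_-$. Here $V_+$ and $V_-$ are the coordinate subspaces corresponding to $w_1,\dots,w_r$ and to $w_1',\dots,w_r'$, and $V_0$ corresponds to the remaining coordinates. We identify both $V_+$ and $V_-$ with $\R^r$. For a linear map $Y:\R^r\to V_0$, define $Y^*:V_0\to\R^r$ by $Y^*y\cdot x=q(y,Yx)$. Given also an $r\times r$ matrix $Z$, put
\[ b^{(r)}_R:=\begin{pmatrix}RI&&\\&I&\\&&R^{-1}I\end{pmatrix},\qquad u(Y,Z):=\begin{pmatrix}I&-Y^*&Z-\frac12Y^*Y\\&I&Y\\&&I\end{pmatrix}. \]
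Then $b_R^{(r)}\in G$, and $u(Y,Z)\in G$ when $Z$ is skew-symmetric. Also $u(Y,Z)u(Y',Z')=u(Y+Y',Z+Z'+S)$, where $S$ is skew-symmetric and bilinear in $Y,Y'$. We consider the groups
\[ U_r^-:=\{u(Y,Z):Z+Z^T\text{ is diagonal}\}\qquad(1\le r\le k) \]
and, for $r=k$ only,
\[ U^+:=\{u(0,Z):Z\in\Sym_k\},\qquad U^0:=\{u(0,\tau I):\tau\in\R\}. \]
In each case Haar measure is Lebesgue measure in the parameters.

\begin{thm}\label{three}
\begin{itemize}
\item[\rm(i)] The pairs $(b^{(r)},U_r^-)$ and $(b^{(k)},U^+)$ are $(k+1)$-expanding.
\item[\rm(ii)] The pair $(b^{(k)},U^0)$ is $(2/k)$-expanding.
\end{itemize}
\end{thm}

Part (ii) is a variant of an estimate from \cite{BGHM}; we include its short proof. We begin with two integrals. For a real matrix $A$ put
\[ \Phi(A):=\det(I+A^TA)^{1/2}=\det(I+AA^T)^{1/2}, \]
with $\Phi(A)=1$ if $A$ has no rows or no columns.

\begin{lem}\label{hua}
Let $A$ have $f$ rows. Let $A'$ be obtained from $A$ by appending a column $c\in\R^f$, and let $A''$ be obtained from $A'$ by appending a row with last entry $z$. Then
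\begin{itemize}
\item[\rm(i)] $\int_{\R^f}\Phi(A')^{-\sigma}\,dc\ll_\sigma\Phi(A)^{1-\sigma}$ for $\sigma>f$;
\smallskip
\item[\rm(ii)] $\int_\R\Phi(A'')^{-\sigma}\,dz\ll_\sigma\Phi(A')^{1-\sigma}\Phi(A)^{-1}$ for $\sigma>1$.
\end{itemize}
\end{lem}

\begin{proof}
We have $\Phi(A')^2=\Phi(A)^2\big(1+c^T(I+AA^T)^{-1}c\big)$, and (i) follows by a linear substitution with Jacobian $\Phi(A)$. Likewise, if $\rho$ is the new row and $P:=(I+A'^TA')^{-1}$, then $\Phi(A'')^2=\Phi(A')^2(1+\rho P\rho^T)$. By Cramer's rule, the last diagonal entry of $P$ is $\gamma:=\Phi(A)^2/\Phi(A')^2$. Completing the square gives $\rho P\rho^T\ge\gamma(z-z_0)^2$ with $z_0$ independent of $z$, which yields (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
Write $b_R=b_R^{(r)}$. Fix a decomposable $v$, representing a subspace $W$ of dimension $m$, and let $u=u(Y,Z)$ range over a compact set. In this proof the implied constants may depend on $v$.

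\smallskip
\textsl{Step 1: a lower bound for $\|b_Ruv\|$.} Let $W_+:=W\cap V_+$, let $W_0$ be the projection of $W\cap(V_+\oplus V_0)$ to $V_0$, and let $W_-$ be the projection of $W$ to $V_-$. Their dimensions $m_+,m_0,m_-$ add up to $m$. Put $l:=m_--m_+$, and let $\pi$ be the orthogonal projection onto $W_*:=W_+\oplus W_0\oplus W_-$.

In a basis of $W$ adapted to the flag $V_+\subset V_+\oplus V_0$, the map $\pi u:W\to W_*$ is block triangular, and its diagonal blocks are invertible and independent of $u$. Hence $\pi uv=\pi v\ne0$, and $uW$ is the graph of a linear map $T_u:W_*\to W_*^\perp$. Since $b_R$ commutes with $\pi$,
\begin{equation}\label{graph}
\|b_Ruv\|=\|\pi v\|\,R^{-l}\,\Phi(b_RT_ub_R^{-1}).
\end{equation}
If $l\le0$, there is nothing more to prove. Otherwise, choose an $l$-dimensional subspace $L$ of $W_-\cap W_+^\perp\subset\R^r$.

Let us compute $T_u$ on $L$. Lift $x\in L$ to $(y_+,y_0,x)\in W$. Let $\tilde y_0$ be the projection of $y_0+Yx$ to $W_0$, and lift it, by a fixed linear section, to $(\tilde y_+,\tilde y_0,0)\in W$. Modulo $W_+$, the point $x+T_ux$ is the image under $u$ of the difference of these two lifts. Consequently, for $e\in V_0\cap W_0^\perp$ and $x'\in V_+\cap W_+^\perp$,
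\begin{equation}\label{entries}
e\cdot T_ux=e\cdot(y_0+Yx),\qquad x'\cdot T_ux=x'\cdot Zx+\psi,
\end{equation}
where
\[ \psi=x'\cdot(y_+-\tilde y_+)-q\big(Yx',\,y_0-\tilde y_0+\tfrac12Yx\big) \]
depends on $u$ only through $Yx$ and $Yx'$. Conjugation by $b_R$ multiplies the two expressions in \eqref{entries} by $R$ and $R^2$ respectively. We shall use that $\Phi(P_1TP_2)\ll\Phi(T)$ for any fixed linear maps $P_1,P_2$.

\smallskip
\textsl{Step 2: proof of} (ii). Let $x$ and $x'$ run through an orthonormal basis of $L$. By Step 1, $\|b_Ruv\|\gg R^{-l}\Phi\big(R^2(\tau I+P)\big)$ for a fixed $l\times l$ matrix $P$. Let $\lambda_1,\dots,\lambda_l\in\mathbb C$ be its eigenvalues. Weyl's inequalities between eigenvalues and singular values give
\[ \Phi\big(R^2(\tau I+P)\big)\ge\prod_{i=1}^l\max\big(1,R^2|\tau+\lambda_i|\big). \]
By H\"older's inequality, the integral over $\tau$ of the $(-2/l)$th power of this product is $O(R^{-2})$. So $\int\|b_Ruv\|^{-2/l}\,du\ll1$. This suffices, because $l\le k$.

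\smallskip
\textsl{Step 3: proof of} (i). We may assume that $m\le k$. Indeed, the matrix of $q$ is orthogonal, so Hodge duality gives a decomposable $v^\dagger$ of degree $2k-m$ with $\|gv\|=\|g^\dagger v^\dagger\|$ for all $g\in\SL_{2k}(\R)$, where $g^\dagger$ is the inverse of the $q$-adjoint of $g$. The automorphism $g\mapsto g^\dagger$ fixes $b_R$ and sends $u(Y,Z)$ to $u(Y,-Z^T)$, so it preserves our groups.

After permuting the coordinates of $\R^r$, we can choose a basis $x_1,\dots,x_l$ of $L$ whose first $l$ coordinates form the identity matrix. Extend it, by vectors whose first $l$ coordinates vanish, to a basis $x_1,\dots,x_{l+l'}$ of $W_+^\perp$ and then to a basis of $\R^r$. Let $e_1,\dots,e_{l''}$ be an orthonormal basis of $V_0\cap W_0^\perp$. Here $l'=r-m_-$ and $l''=2k-2r-m_0$, so that
\[ s:=l''+2l'+l+1=2k+1-m\ge k+1 . \]
It is thus enough to show that $\int\|b_Ruv\|^{-s}\,du\ll1$.

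Put $z_{ij}:=x_i\cdot Zx_j$. For $1\le j\le l$, call
\[ Yx_j\quad\text{and}\quad z_{ij}\ \ (1\le i\le j\ \text{ or }\ l<i\le l+l') \]
the \textsl{variables of level $j$}. All these variables together can be completed to linear coordinates on the space of parameters in such a way that, once the additional coordinates are fixed,
\begin{equation}\label{sym}
z_{ji}=\pm z_{ij}+\mathrm{const}\qquad(1\le i<j\le l).
\end{equation}
For $U^+$ this is clear. For $U_r^-$, write $Z=S+\diag(\delta_1,\dots,\delta_r)$ with $S$ skew-symmetric, and include $\delta_{l+1},\dots,\delta_r$ among the additional coordinates. By the choice of basis, each $\delta_j$ with $j\le l$ occurs only in $z_{jj}$, with coefficient one, while the numbers $x_i\cdot Sx_j$ with $i<j$ are coordinates for $S$. We now fix the additional coordinates; all bounds will be uniform in them.

By Step 1, $\|b_Ruv\|\gg R^{-l}\Phi(A)$, where the $j$th column of $A$, for $1\le j\le l$, consists of the numbers
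\[ R\,(e_i\cdot Yx_j+\mathrm{const})\quad(i\le l''),\qquad R^2(z_{ij}+\psi_{ij})\quad(i\le l+l'), \]
and $\psi_{ij}$ is a function of $Yx_i$ and $Yx_j$. Let $A_j$ be the submatrix formed by the first $j$ columns of $A$, with the rows corresponding to $x_{j+1},\dots,x_l$ deleted. By \eqref{sym}, it involves only variables of level at most $j$. One passes from $A_{j-1}$ to $A_j$ by appending a column of length $l''+l'+j-1$ and then a row, and $z_{jj}$ occurs only in the last entry of that row.

Let $\sigma>l''+l'+j$. We integrate $\Phi(A_j)^{-\sigma}$ over $z_{jj}$ by Lemma \ref{hua}(ii). Next we integrate over the other variables of level $j$ by Lemma \ref{hua}(i), with exponent $\sigma-1$. Here the $W_0$-component of $Yx_j$ ranges over a bounded set, and for each of its values the passage from the remaining variables to the entries of the new column is triangular, with Jacobian $R^{l''+2(l'+j-1)}$. The result is
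\[ \int_{\text{level }j}\Phi(A_j)^{-\sigma}\ll R^{-(l''+2l'+2j)}\,\Phi(A_{j-1})^{1-\sigma}. \]
Apply this for $j=l,l-1,\dots,1$ with $\sigma=s-l+j=l''+2l'+j+1$. Since $\sum_{j=1}^l(l''+2l'+2j)=ls$, we get $\int\Phi(A)^{-s}\ll R^{-ls}$, as required.
\end{proof}

\section{A mean value theorem}\label{meanvalue}

We keep the notation of \S\ref{examples}. Let $K:=G\cap\mathrm O(2k)$, a maximal compact subgroup of $G$. For $\sigma_1\ge\dots\ge\sigma_k\ge1$, let $a(\sigma)\in G$ multiply $w_j$ by $\sigma_j$ and $w_j'$ by $\sigma_j^{-1}$. Fix an orthogonal map $\iota$ with $q(\iota\xi,\iota\xi)=\sum_j\eta_j\xi_j^2$, and for $\tau\in\R_{>0}^{2k}$ put
\[ D_\tau:=\diag(\sqrt{\tau_1},\dots,\sqrt{\tau_{2k}}),\qquad\Lambda_\tau:=\iota D_\tau\Z^{2k}. \]
The group $U_r^-$ is not contained in $G$. In the next proof, its missing diagonal directions are supplied by small changes of $\tau$.

\begin{prop}\label{orbit}
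For every compact interval $J\subset\R_{>0}$ and every $\ve>0$,
\[ \int_{J^{2k}}\int_K\alpha\big(a(\sigma)\kappa\Lambda_\tau\big)^{k+1}\,d\kappa\,d\tau\ll\sigma_1^\ve . \]
\end{prop}

\begin{proof}
Let $R\ge2$ be a constant to be chosen in terms of $k$ and $\ve$. Dependence on $R$ will be indicated. We may assume that $\sigma_j=R^{m_j}$ with integers $m:=m_1\ge\dots\ge m_k\ge m_{k+1}:=0$. Put
\[ a_i:=a\big(R^{\min(m_1,i)},\dots,R^{\min(m_k,i)}\big),\qquad 0\le i\le m. \]
For $i<m$ let $r_i:=\card\{j:m_j>i\}$ and $\nu_i:=i-m_{r_i+1}$. Then $a_{i+1}=b_R^{(r_i)}a_i$. The numbers $\nu_i$ are nonnegative integers, and each value is taken at most $k$ times. At the $i$th step we use the decomposition $V_+\oplus V_0\oplus V_-$ with $r=r_i$. The matrix $a_i$ acts on $V_\pm$ by $R^{\pm i}$, and its eigenvalues on $V_0$ lie between $R^{\nu_i-i}$ and $R^{i-\nu_i}$.

Let $Y_i$, $S_i$, $\delta_i$ be independent random matrices. We take $Y_i$ and $S_i$ uniform in the unit balls of the spaces of linear maps $\R^{r_i}\to V_0$ and of skew-symmetric $r_i\times r_i$ matrices, and $\delta_i$ diagonal of size $2k$ with independent entries $\delta_{ij}$ uniform in $[-1,1]$. Given $\kappa\in K$ and $\tau$, set $h_0:=\kappa$, $D_0:=D_\tau$ and
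\[ h_{i+1}:=a_i^{-1}u(Y_i,S_i)a_i\,h_i,\qquad D_{i+1}:=\exp(R^{-2i}\delta_i)D_i,\qquad\Lambda_i:=a_ih_i\iota D_i\Z^{2k}. \]
Since $a_i^{-1}u(Y_i,S_i)a_i=I+O(R^{-\nu_i})$ and $\sum_iR^{-\nu_i}\le2k$, the elements $h_i$ lie in a compact subset of $G$ that depends only on $k$. By construction,
\[ \Lambda_{i+1}=g_i\Lambda_i,\qquad g_i:=b_R^{(r_i)}u(Y_i,S_i)\exp(E_i), \]
where $E_i:=R^{-2i}a_iX_ia_i^{-1}$ and $X_i:=(h_i\iota)\delta_i(h_i\iota)^{-1}$.

Let $Z_i:V_-\to V_+$ be the upper right block of $X_i$. It is also the upper right block of $E_i$, and all other blocks of $E_i$ are $O(R^{-\nu_i})$. So $\exp(\pm E_i)=u(0,\pm Z_i)+O(R^{-\nu_i})$. Conjugation by $b_R^{(r_i)}$ increases norms by a factor of at most $R^2$. Hence, if $\nu_i\ge2$, then
\begin{equation}\label{step}
\|g_iv\|\gg\big\|b_R^{(r_i)}u(Y_i,S_i+Z_i)v\big\|\quad\text{for all decomposable }v.
\end{equation}

Condition on the random matrices of index less than $i$, so that $h_i$ is fixed. For $x\in V_-$, let $\ell_j(x)$ be the $j$th coordinate of $(h_i\iota)^{-1}x$. Then for $x,x'\in V_-$,
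\[ x'\cdot Z_ix=q(X_ix,x')=\sum_{j=1}^{2k}\eta_j\delta_{ij}\,\ell_j(x)\ell_j(x'). \]
As $\sum_j\ell_j(x)^2\asymp\|x\|^2$, the Cauchy--Binet formula shows that some $r_i$ of the forms $\ell_j$ are the rows of a matrix $P$ with $\|P^{\pm1}\|\ll1$. Condition also on the $\delta_{ij}$ belonging to the other forms. Then $Z_i=P^T\delta'P+Z'$, where $Z'$ is fixed and bounded, and $\delta'$ is diagonal with independent uniform entries. The matrix $\gamma:=\diag(P^T,I,P^{-1})$ commutes with $b_R^{(r_i)}$, and
\[ u(Y_i,S_i+Z_i)=\gamma\,u\big(Y_iP^{-1},\,P^{-T}S_iP^{-1}+\delta'\big)\,\gamma^{-1}u(0,Z'). \]
The second factor on the right is a random element of $U_{r_i}^-$ whose law has bounded support and bounded density. So \eqref{step}, Theorem \ref{three}(i) and Proposition \ref{uniform}(i) show that the conditional expectation of $\|g_iv\|^{-(k+1)}$ is $O\big(R^\ve\|v\|^{-(k+1)}\big)$.

For the at most $2k$ indices with $\nu_i<2$ we use the trivial bound $O_R\big(\|v\|^{-(k+1)}\big)$. Since $\det g_i\asymp1$, we may rescale each $g_i$ to have determinant one and apply Lemma \ref{chain}. We obtain
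\begin{equation}\label{walk}
\E\,\alpha(\Lambda_m)^{k+1}\ll_R(cR^\ve)^m\le\sigma_1^{2\ve},
\end{equation}
where $c$ is independent of $R$, and $R$ has now been chosen so that $R^\ve\ge c$. This bound is uniform for $\kappa\in K$ and for $\tau$ in any compact subset of $\R_{>0}^{2k}$.

It remains to remove the perturbations. We have $h_m=h\kappa$ and $D_m=D_{\tau'}$ with $\tau_j'=\rho_j\tau_j$, where the bounded random element $h\in G$ and the random numbers $\rho_j\in[e^{-3},e^3]$ do not depend on $\kappa$ or $\tau$. Use the Iwasawa decomposition associated with the negative roots to write $h=h'\kappa'$, where $\kappa'\in K$ and $a(\sigma)h'a(\sigma)^{-1}$ is bounded uniformly in $\sigma$. Then $\alpha(\Lambda_m)\asymp\alpha\big(a(\sigma)\kappa'\kappa\Lambda_{\tau'}\big)$. Integrate \eqref{walk} over $\kappa\in K$ and $\tau\in[e^{-3}\min J,e^3\max J]^{2k}$, and inside the expectation change variables to $\kappa'\kappa$ and $\tau'$. This proves the proposition, with $2\ve$ in place of $\ve$.
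\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
Fix $\tau\in J^{2k}$, and let $\xx$ be a tuple with all $\|x_j\|\le M$ and $\|A_\xx(\tau)\|\le\Delta$. Let $\xi_1,\dots,\xi_n\in\Z^{2k}$ be the rows of the matrix with columns $x_1,\dots,x_{2k}$, and put $v_i:=\iota D_\tau\xi_i\in\Lambda_\tau$. These vectors determine $\xx$ and have norm $O(M)$, and the entries of $A_\xx(\tau)$ are the numbers $q(v_i,v_{i'})$. It follows that $|q(w,w)|\ll1$ on the ellipsoid
\[ \mathcal E:=\Big\{\Delta^{-1/2}\sum_{i=1}^nc_iv_i+M^{-1}y\ :\ c\in\R^n,\ y\in\R^{2k},\ \|c\|^2+\|y\|^2\le1\Big\}. \]
Choose linear coordinates $z_j$ in which $\mathcal E$ is the unit ball and $q(w,w)=\sum_j\lambda_jz_j^2$. Then $0<|\lambda_j|\ll1$, and we may assume that $\lambda_j$ has sign $\eta_j$. The map $g$ which sends $w$ to $\iota\big((|\lambda_j|^{1/2}z_j)_j\big)$ belongs to $G$ and is bounded on $\mathcal E$. Thus
\[ \|g\|\ll M\qquad\text{and}\qquad\|gv_i\|\ll\Delta^{1/2}\quad(1\le i\le n). \]
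The same inequalities hold for $g'g$, with $g'$ in a fixed compact neighborhood of the identity in $G$. By \eqref{lip}, the number of tuples $\xx$ is therefore
\[ \ll\int_{\|g\|\ll M}\card\big\{w\in g\Lambda_\tau:\|w\|\ll\Delta^{1/2}\big\}^n\,dg\ll\Delta^{kn}\int_{\|g\|\ll M}\alpha(g\Lambda_\tau)^n\,dg, \]
where $dg$ is Haar measure on the unimodular group $G$.

In the Cartan coordinates $g=\kappa'a(\sigma)\kappa$ one has
\[ dg\ll\prod_{j=1}^k\sigma_j^{2(k-j)}\frac{d\sigma_j}{\sigma_j}\,d\kappa'\,d\kappa, \]
because the positive roots are $\sigma_i\sigma_j^{\pm1}$ for $i<j$, each with multiplicity one. The region $\sigma_1\ll M$ has mass $O(M^{k(k-1)}\log2M)$ for the measure on the right. Since $n=k+1$, integration over $\tau$ and Proposition \ref{orbit} finish the proof.
\end{proof}

\section{Bounds for Epstein zeta functions}\label{zeta}

Fix a compact $\Omega\subset\Pn$. Let $\omega$ be a smooth function supported in $[1,4]$, and consider the Siegel transform
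\begin{equation}\label{siegel}
F(Q):=M^{-n/2}\sum_{x\in\Z^n}h\big(Q[x]/M^2\big),\qquad h(y):=\omega(y)y^{-it}.
\end{equation}
The implied constants below depend on $\omega$ only through bounds for its derivatives.

\begin{prop}\label{dyadic}
Let $0<\ve<1$, $t\ge2$ and $1\le M\le t^{1/2+\ve}$. Then
\begin{itemize}
\item[\rm(i)] $\|F\|_{L^{2n-2}(\Omega)}\ll t^{O(\ve)}$ if $n\ge3$;
\smallskip
\item[\rm(ii)] $\|F\|_{L^{p_1}(\Omega)}\ll t^{1/2+O(\ve)}$ and $\|F\|_{L^\infty(\Omega)}\ll t^{(n-2)/4+O(\ve)}$ if $n\ge5$, where $p_1:=4N/(n-4)$.
\end{itemize}
\end{prop}

\begin{proof}
By Fourier inversion,
\[ h(y)=\int_\R H(\tau)e^{-it\tau y}\,d\tau,\qquad H(\tau):=\frac t{2\pi}\int\omega(y)e^{it(\tau y-\log y)}\,dy. \]
The second derivative test gives $H(\tau)\ll t^{1/2}$. For $\tau$ outside $J:=[\frac18,2]$, integration by parts gives $H(\tau)\ll_A\big(t(1+|\tau|)\big)^{-A}$ for every $A$. So $h_0(y):=\int_JH(\tau)e^{-it\tau y}\,d\tau$ equals $h(y)+O_A(t^{-A})$ on $\R$; in particular, it is bounded. Fix a smooth compactly supported $\varphi:\R^n\to[0,1]$ which equals $1$ at every $x$ such that $Q[x]\le4$ for some $Q\in\Omega$. Then $F=F_0+O(1)$ on $\Omega$, where
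\[ F_0(Q):=M^{-n/2}\sum_{x\in\Z^n}\varphi(x/M)\,h_0\big(Q[x]/M^2\big),\qquad Q\in\Sym_n. \]

(i) Let $k=n-1$. Choose a Schwartz function $\chi\ge0$ on $\Sym_n$ such that $\chi\ge1$ on $\Omega$ and $\int\chi(Q)e^{-i\,\mathrm{tr}(QA)}\,dQ=0$ for $\|A\|>1$. Expanding the power, we get
\[ \int_\Omega|F_0|^{2k}\,dQ\le M^{-nk}\sum_{\|x_j\|\ll M}|I(\xx)|, \]
where
\[ I(\xx):=\int\chi(Q)\prod_{j\le k}h_0\big(Q[x_j]/M^2\big)\prod_{j>k}\overline{h_0\big(Q[x_j]/M^2\big)}\,dQ. \]
Clearly $I(\xx)\ll1$. Inserting the definition of $h_0$ and integrating over $Q$ first, we also have
\begin{equation}\label{Ibound}
I(\xx)\ll t^k\,\vol\big\{\tau\in J^{2k}:\|A_\xx(\tau)\|\le M^2/t\big\}.
\end{equation}
We claim that, with $J':=[\frac1{16},3]$,
\begin{equation}\label{Ibound2}
I(\xx)\ll M^{2k}\,\vol\big\{\tau\in J'^{\,2k}:\|A_\xx(\tau)\|\le2t^{2\ve}\big\}.
\end{equation}
Since $-nk+2k+k(k-1)=0$, statement (i) follows from this and Theorem \ref{count}.

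If $t\le M^2$, then \eqref{Ibound2} is immediate from \eqref{Ibound}. Suppose that $t>M^2$. We may assume that the set in \eqref{Ibound} contains a point $\tau_0$; note that $\|A_\xx(\tau_0)\|\le1$. Let $\lambda_1,\dots,\lambda_{2k}\ll1$ be the singular values, zeros included, of the linear map $\tau\mapsto M^{-2}A_\xx(\tau)$, with respect to a fixed Euclidean structure on $\Sym_n$. Put
\[ \mathcal B(y):=y^k\prod_{j=1}^{2k}(1+y\lambda_j)^{-1}. \]
Then $\mathcal B(1)\asymp1$, and \eqref{Ibound} gives $I(\xx)\ll\mathcal B(t)$. As $\log\mathcal B$ is a concave function of $\log y$ and $1\le M^2\le t$,
\[ I(\xx)\ll\min\big(\mathcal B(1),\mathcal B(t)\big)\le\mathcal B(M^2). \]
On the other hand, the set in \eqref{Ibound2} contains a box centered at $\tau_0$, with axes along the singular directions and sides $\gg(1+M^2\lambda_j)^{-1}$. This proves the claim.

\smallskip
(ii) We now use \S\ref{examples} with $k=r=n$. For $B\in\Sym_n$ put
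\[ \theta(B):=\sum_{x\in\Z^n}\varphi(x/M)e^{-\pi iB[x]},\qquad\beta(B):=\alpha\big(b^{(n)}_Mu(0,B)\Z^{2n}\big). \]
The function $\beta$ is periodic under integral symmetric matrices, and $\beta\ll M^n$. Expand $|\theta(B)|^2$, let $x$ be the difference of the two summation variables, and apply Poisson summation in the remaining variable. Together with \eqref{lip}, this gives
\[ |\theta(B)|^2\ll M^n\sum_{x,z\in\Z^n}\big(1+M\|z+Bx\|+\|x\|/M\big)^{-2n-1}\ll M^n\beta(B). \]
Thus, with $S:=t/(\pi M^2)\gg t^{-2\ve}$,
\begin{equation}\label{thetabound}
F_0(Q)=M^{-n/2}\int_JH(\tau)\theta(\tau SQ)\,d\tau\ll t^{1/2}\int_J\beta(\tau SQ)^{1/2}\,d\tau.
\end{equation}
Uniformly in $\tau\in J$ and in $Q\in\Omega$ respectively, we have
\begin{equation}\label{two}
\int_\Omega\beta(\tau SQ)^{n+1}\,dQ\ll t^{O(\ve)},\qquad\int_J\beta(\tau SQ)^{2/n}\,d\tau\ll t^{O(\ve)}.
\end{equation}
The first bound follows from periodicity, Theorem \ref{three}(i) and Proposition \ref{uniform}(ii) for $U^+$. For the second, cover $SJ$ by $O(1+S)$ intervals $[y_0,y_0+1]$. The matrix $\gamma:=\diag(Q^{1/2},Q^{-1/2})$ commutes with $b^{(n)}_M$ and conjugates $u(0,yI)$ into $u(0,yQ)$. So
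\[ \beta\big((y_0+y)Q\big)\asymp\alpha\big(b_M^{(n)}u(0,yI)\Lambda\big),\qquad\Lambda:=\gamma^{-1}u(0,y_0Q)\Z^{2n}, \]
and $\alpha(\Lambda)\ll1$ by periodicity. Now Theorem \ref{three}(ii) and Proposition \ref{uniform}(ii) apply.

The number $p_1$ satisfies $\frac12=\frac2n\big(1-\frac1{p_1}\big)+\frac{n+1}{p_1}$. By H\"older's inequality,
\[ \Big(\int_J\beta^{1/2}\,d\tau\Big)^{p_1}\le\Big(\int_J\beta^{2/n}\,d\tau\Big)^{p_1-1}\int_J\beta^{n+1}\,d\tau. \]
Integrating over $\Omega$ and using \eqref{thetabound} and \eqref{two}, we get the first bound in (ii). The second follows from \eqref{thetabound}, \eqref{two} and the inequality $\beta^{1/2}\ll M^{n/2-2}\beta^{2/n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We begin with the upper bounds. Define
\[ V_s(y):=\frac1{2\pi i}\int_{\mathrm{Re}\,z=n}\frac{\Gamma(s+z)}{\Gamma(s)}(\pi y)^{-z}e^{z^2}\frac{dz}z,\qquad\Sigma(Q,s):=\sum_{x\ne0}\frac{V_s(Q[x])}{Q[x]^s}. \]
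Let $s=\frac n4+it$ with $2\le T\le t\le T+1$. Moving the contour and applying \eqref{fe}, as in \cite[Theorem 5.3]{IK}, we obtain for $Q\in\Omega$
\[ |\zeta_Q(s)|\ll|\Sigma(Q,s)|+|\Sigma(Q^{-1},s)|+1 . \]
Inversion is a diffeomorphism of $\Pn$, so it is enough to estimate $\Sigma(Q,s)$ on arbitrary compact sets. By Stirling's formula, as in \cite[Proposition 5.4]{IK},
\[ y^jV_s^{(j)}(y)\ll_{j,A}(1+y/T)^{-A}. \]
This holds uniformly when $s$ is moved by at most $\frac14$. By Cauchy's estimate it therefore holds for $\partial_tV_s$ as well.

Take a smooth partition of unity $1=\sum_M\omega_0(y/M^2)$, where $M^2$ runs through the integral powers of $2$ and $\omega_0$ is supported in $[1,4]$. The terms with $M<1$ or $M>T^{1/2+\ve}$ contribute $O(1)$. Hence
\[ |\Sigma(Q,s)|\le\sum_{1\le M\le T^{1/2+\ve}}|F_{M,t}(Q)|+O(1), \]
where $F_{M,t}$ is given by \eqref{siegel} with $\omega(y)=\omega_0(y)y^{-n/4}V_s(M^2y)$. The function $\partial_tF_{M,t}$ is again of the form \eqref{siegel}, and in both cases the derivatives of the weights are bounded uniformly in $M$ and $t$. Since
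\[ \sup_{T\le t\le T+1}|F_{M,t}|\le\int_T^{T+1}\big(|F_{M,t}|+|\partial_tF_{M,t}|\big)\,dt, \]
Minkowski's inequality and Proposition \ref{dyadic}(i) give \eqref{supbound}. Negative $t$ are handled by complex conjugation, so $\mu_n(p)\le0$ for $p\le2n-2$.

For $n\ge5$, Proposition \ref{dyadic}(ii) gives $\mu_n(p_1)\le\frac12=\frac{n-2}4-\frac N{p_1}$, and it recovers Blomer's bound $\mu_n(\infty)\le\frac{n-2}4$. By logarithmic convexity of $L^p$-norms, $\mu_n(p)\le\frac{n-2}4-\frac Np$ for all $p\ge p_1$.

\smallskip
It remains to prove (iii). For large $T$ put
\[ \mathcal N(y):=\sum_{x\ne0}\exp\big(-T^2(\log Q[x]-y)^2\big). \]
Then $\int_\R\mathcal N(y)e^{-sy}\,dy=\sqrt\pi\,T^{-1}e^{s^2/(4T^2)}\zeta_Q(s)$ for $\mathrm{Re}\,s>n/2$. Invert this transform, move the contour past the pole to the critical line, and apply Plancherel's theorem. This yields
\begin{align*}
\mathcal M(Q,T)&:=\frac1T\int_\R\big|\zeta_Q(\tfrac n4+it)\big|^2e^{-t^2/(2T^2)}\,dt\\
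&\asymp T\int_\R\big|\mathcal N(y)-cT^{-1}e^{ny/2}\big|^2e^{-ny/2}\,dy,
\end{align*}
where $c=c(Q,T)\ll1$ for $Q$ in a compact set. Keeping only those $y$ within $1/T$ of the logarithm of the minimum of $Q$, we see that $\mathcal M(Q,T)\gg1$. Therefore $\mu_n(p)\ge\mu_n(2)\ge0$.

Next let $\Omega_T$ be the set of $Q$ with $\|Q-\rho I\|\le1/T$ for some $\rho\in[1,2]$. These sets lie in a fixed compact subset of $\Pn$, and $\vol(\Omega_T)\gg T^{-N}$. Fix a small $\delta>0$. For $Q\in\Omega_T$ and integers $m\in[\delta T/2,\delta T]$, the intervals $|y-\log(\rho m)|\le1/T$ are disjoint. On the $m$th of them we have $\mathcal N(y)\gg r_n(m)$, the number of representations of $m$ as a sum of $n$ squares, while $cT^{-1}e^{ny/2}\ll\delta m^{n/2-1}$. Moreover, $\sum_mr_n(m)\gg(\delta T)^{n/2}$ for large $T$. None of these implied constants depends on $\delta$. So, if $\delta$ is small enough, the integral of $\mathcal N(y)-cT^{-1}e^{ny/2}$ over the union of the intervals is $\gg_\delta T^{n/2-1}$. This union has measure $O(1)$, and $e^y\ll T$ on it. By the Cauchy--Schwarz inequality, $\mathcal M(Q,T)\gg T^{(n-2)/2}$.

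This proves (iii) for $p=\infty$. For $2\le p<\infty$, H\"older's inequality gives
\[ \frac1T\int_\R\int_{\Omega_T}\big|\zeta_Q(\tfrac n4+it)\big|^p\,e^{-t^2/(2T^2)}\,dQ\,dt\gg T^{p(n-2)/4-N}. \]
Since $\mu_n(p)\ge0$, the left-hand side is $O(T^{p\mu_n(p)+\ve})$, and (iii) follows.
\end{proof}

Corollary \ref{L4} is the case $p=4$ of Theorem \ref{main}(i).

\begin{proof}[Proof of Corollary \ref{generic}]
Let $p=2n-2$, and fix $\Omega$ and $\ve$. By \eqref{supbound} and Markov's inequality, the set of $Q\in\Omega$ for which the integral in (i) exceeds $T^{1+2\ve}$ has measure $O(T^{-\ve})$. This is summable over $T=2^j$. Similarly, the set of $Q\in\Omega$ for which $\sup_{T\le t\le T+1}|\zeta_Q(\frac n4+it)|^p>T^{1+2\ve}$ has measure $O(T^{-1-\ve})$, which is summable over integers $T$. Now apply the Borel--Cantelli lemma, and let $\Omega$ and $\ve$ run through suitable sequences.
\end{proof}

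\section{Concluding remarks}\label{cr}

\subsection{The remaining exponents}
It seems reasonable to expect equality in Theorem \ref{main}(iii) for all $p$, which would place the transition at $p=2n+6+\frac8{n-2}$. Our argument stops at $2n-2$ because \eqref{Ibound} ignores the oscillation of $H$. For general $k$ and $\Delta=1$, the pigeonhole principle shows that the sum in Theorem \ref{count} is $\gg M^{2kn-n(n+1)}$, and this exceeds the diagonal contribution $M^{k(n-2)}$ as soon as $k\ge n$.

\subsection{Asymptotic formulas}
The factor $T^\ve$ in \eqref{supbound} arises in part from using the contraction inequalities at their critical exponent. It would be interesting to replace it by a power of $\log T$, and to decide whether the moments of order at most $2n-2$ over compact sets are asymptotically Gaussian, as the random wave model suggests.

\subsection{The Lindel\"of hypothesis for generic forms}
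One expects Corollary \ref{generic}(ii) to hold with exponent zero. By Theorem \ref{main}(iii), this cannot be proved by bounding higher and higher moments over a fixed open set of forms: neighborhoods of the rational forms would first have to be removed.

\begin{thebibliography}{KKLM}

\bibitem[BH]{BH} J. Bajpai and K. Holm, \textsl{Spectral $L^2$-bounds on Eisenstein series and Diophantine properties of quadratic forms}, preprint (2026), arXiv:2610.37420.

\bibitem[BQ]{BQ} Y. Benoist and J.-F. Quint, \textsl{Random walks on finite volume homogeneous spaces}, Invent. Math. \textbf{187} (2012).

\bibitem[Bl]{Bl} V. Blomer, \textsl{Epstein zeta-functions, subconvexity, and the purity conjecture}, J. Inst. Math. Jussieu \textbf{19} (2020).

\bibitem[BGHM]{BGHM} P. Buterus, F. G\"otze, T. Hille and G. Margulis, \textsl{Distribution of values of quadratic forms at integral points}, Invent. Math. \textbf{227} (2022).

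\bibitem[EMM]{EMM} A. Eskin, G. Margulis and S. Mozes, \textsl{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. \textbf{147} (1998).

\bibitem[Hua]{Hua} L. K. Hua, \textsl{Harmonic analysis of functions of several complex variables in the classical domains}, Amer. Math. Soc., 1963.

\bibitem[Hum]{Hum} P. Humphries, \textsl{Equidistribution in shrinking sets and $L^4$-norm bounds for automorphic forms}, Math. Ann. \textbf{371} (2018).

\bibitem[IK]{IK} H. Iwaniec and E. Kowalski, \textsl{Analytic number theory}, Amer. Math. Soc., 2004.

\bibitem[IS]{IS} H. Iwaniec and P. Sarnak, \textsl{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. \textbf{141} (1995).

\bibitem[KKLM]{KKLM} S. Kadyrov, D. Kleinbock, E. Lindenstrauss and G. Margulis, \textsl{Singular systems of linear forms and non-escape of mass in the space of lattices}, J. Anal. Math. \textbf{133} (2017).

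\bibitem[KKL]{KKL} D. Kelmer, A. Kontorovich and C. Lutsko, \textsl{Mean square bounds on Eisenstein series}, Int. J. Number Theory \textbf{20} (2024).

\bibitem[Ro]{Rog} C. A. Rogers, \textsl{Mean values over the space of lattices}, Acta Math. \textbf{94} (1955).

\bibitem[Sa]{Sar} P. Sarnak, \textsl{Spectra of hyperbolic surfaces}, Bull. Amer. Math. Soc. \textbf{40} (2003).

\bibitem[Sc1]{Sch1} W. M. Schmidt, \textsl{A metrical theorem in geometry of numbers}, Trans. Amer. Math. Soc. \textbf{95} (1960).

\bibitem[Sc2]{Sch2} W. M. Schmidt, \textsl{Asymptotic formulae for point lattices of bounded determinant and subspaces of bounded height}, Duke Math. J. \textbf{35} (1968).

\bibitem[Sp]{Spi} F. Spinu, \textsl{The $L^4$ norm of the Eisenstein series}, Ph.D. thesis, Princeton University, 2003.

\bibitem[Va]{Van} J. M. VanderKam, \textsl{Correlations of eigenvalues on multi-dimensional flat tori}, Comm. Math. Phys. \textbf{210} (2000).

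\bibitem[Zh]{Zh} L. Zhang, \textsl{Quantum unique ergodicity of degenerate Eisenstein series on $\mathrm{GL}(n)$}, Comm. Math. Phys. \textbf{369} (2019).

\end{thebibliography}

\end{document}
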